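\documentclass[11pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand\eps{\varepsilon}
\newcommand\tO{\widetilde O}
\newcommand\cP{\mathcal P}
\newcommand\F{\mathbb F}
\newcommand\one{\mathbf 1}
\newcommand\vol{\operatorname{vol}}
\newcommand\first{\operatorname{start}}
\newcommand\last{\operatorname{end}}
\newcommand\tr{^{\mathsf T}}

\begin{document}

\title{Deterministic Graph Sparsification in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic almost-linear time algorithm that sparsifies a weighted undirected graph while preserving every cut, and indeed the whole Laplacian quadratic form, within a factor $1\pm\eps$. Suppose the graph has $n$ vertices, $m$ edges and polynomially bounded weights, and that $1/\eps$ is at most polylogarithmic. For any constant $\delta>0$, we find a sparsifier with $\tO(n)$ edges in $\tO(m+n^{1+\delta})$ time, where the number of log factors depends on $\delta$. The time is thus near-linear as soon as $m\geq n^{1+\delta}$.

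Randomized near-linear time algorithms go back to Bencz\'ur and Karger (STOC'96) for cuts, and to Spielman and Teng (STOC'04) for quadratic forms. The earlier deterministic algorithms known to us take at least quadratic time, or lose at least a polylogarithmic factor in accuracy, or are accurate only on small cuts.

The core of the algorithm signs the edges of a graph so that, outside a small set of vertices, the signed adjacency matrix has small norm. We construct an almost-linear number of closed walks such that any signing making about half of them negative has this property. Such a signing is then found greedily.
\end{abstract}

\section{Introduction}
Let $G$ be an undirected graph with $n$ vertices, $m$ edges and positive edge weights $w$. It has no loops or parallel edges. Its \emph{Laplacian} $L_G$ is the symmetric matrix with
\[x\tr L_Gx=\sum_{uv\in E}w_{uv}(x_u-x_v)^2 .\]
An \emph{$\eps$-sparsifier} of $G$ is a reweighted subgraph $H$ such that
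\[(1-\eps)\,x\tr L_Gx\;\leq\; x\tr L_Hx\;\leq\;(1+\eps)\,x\tr L_Gx\qquad\text{for all }x\in\mathbb R^V.\]
Taking $x$ to be the indicator vector of a vertex set shows that $H$ preserves the weight of every cut within a factor $1\pm\eps$.

Sparsifying by random sampling is the first step of many fast graph algorithms, and often the only step that needs randomness. We show that this step can be done deterministically in almost-linear time, and in near-linear time unless the graph is already very sparse.

\subsection{Previous work}
Nagamochi and Ibaraki \cite{NI92} gave a deterministic linear time algorithm for unweighted graphs that keeps $O(kn)$ edges and preserves all cuts of size at most $k$. Karger \cite{Kar99} showed that random sampling preserves all cuts approximately. In 1996, Bencz\'ur and Karger \cite{BK96} used non-uniform sampling to get down to $O(n\log n/\eps^2)$ edges in near-linear time. Spielman and Teng \cite{ST11} introduced the stronger spectral notion defined above, and obtained $n\log^{O(1)}n/\eps^2$ edges by sampling inside expanders. Spielman and Srivastava \cite{SS11} reduced this to $O(n\log n/\eps^2)$ edges, and Lee and Sun \cite{LS17} reached $O(n/\eps^2)$ edges, still in near-linear time for constant $\eps$. All these sampling algorithms are randomized.

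On the deterministic side, Batson, Spielman, and Srivastava \cite{BSS12} construct $O(n/\eps^2)$ edges in $O(mn^3/\eps^2)$ time, and Zouzias \cite{Zou12} lowered the polynomial. Doron et al.~\cite{DMVZ20} derandomized the sampling in small space. The closest result we know of is a recent preprint of Li and Vaughn \cite{LV26}, which for constant $\eps$ gets $\tO(n)$ edges in $m^{1+o(1)}+\tO(n^2)$ time.\footnote{We quote this bound from memory. Nothing below depends on it.} This is almost linear when $m=n^{2-o(1)}$. For sparser graphs, Chuzhoy et al.~\cite{CGLNPS20} get $m^{1+O(1/r)+o(1)}$ time for any constant $r$, but with an approximation factor of $(\log n)^{O(r^2)}$ in place of $1\pm\eps$.

The lack of a fast and accurate deterministic sparsifier has shaped the work on minimum cuts. Karger's near-linear time algorithm \cite{Kar00} starts by sampling. Kawarabayashi and Thorup \cite{KT19} obtained the first deterministic near-linear time algorithm for simple graphs by contracting vertex sets instead, and Henzinger, Rao, and Wang \cite{HRW17} made it faster. For weighted graphs, Li \cite{Li21} and Henzinger et al.~\cite{HLRW24} derandomized just enough of the sampling to keep the minimum cuts small and the other cuts from becoming smaller. These methods use that a small cut has a short description in terms of clusters. They give no accuracy for a general cut.

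\subsection{Main results}
\begin{theorem}\label{thm:main}
For every constant $\delta>0$ there is a constant $C$ with the following property. Given $\eps\in(0,1/2]$ and a graph with $n$ vertices, $m$ edges and integer weights in $[1,W]$, we can deterministically construct an $\eps$-sparsifier with
\[O\!\left(n\Big(\frac{\log(nW)}{\eps}\Big)^{C}\right)\text{ edges in }
O\!\left((m+n^{1+\delta})\Big(\frac{\log(nW)}{\eps}\Big)^{C}\right)\text{ time.}\]
\end{theorem}

\begin{corollary}\label{cor:forms}
Let $G$ be connected with polynomially bounded integer weights, and let $1/\eps\leq\log^{O(1)}n$. We can deterministically construct an $\eps$-sparsifier
\begin{itemize}
\item[(i)] with $O(n^{1+\delta})$ edges in $m\log^{O(1)}n$ time, for any constant $\delta>0$, or
\item[(ii)] with $n^{1+o(1)}$ edges in $m^{1+o(1)}$ time.
\end{itemize}
\end{corollary}
\begin{proof}
For (i), return $G$ if $m\leq n^{1+\delta}$, and otherwise apply Theorem~\ref{thm:main}. For (ii), the algorithm is uniform in $\delta$, so we can let $\delta$ tend to zero sufficiently slowly with $n$.
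\end{proof}

As applications, Section~\ref{sec:apps} gives deterministic $\tO(m+n^{1+\delta})$ time algorithms for Laplacian systems and for approximate minimum cuts between all pairs of vertices.

Theorem~\ref{thm:main} does not match the randomized algorithms in every respect. The exponent $C$ grows as $\delta$ shrinks, the dependence on $\eps$ is much worse than $\eps^{-2}$, and we do not get near-linear time and size simultaneously when $m=n^{1+o(1)}$.

\subsection{Technical result}
A \emph{signing} of an unweighted graph is a map $\sigma:E\to\{-1,1\}$. Let $A_\sigma$ be the adjacency matrix with each edge $e$ entered as $\sigma(e)$. If we delete the negative edges and double the positive ones, then the adjacency matrix changes by exactly $A_\sigma$. We therefore want $A_\sigma$ to have small spectral norm, as it would if the signs were random. Signings of this kind were studied by Bilu and Linial \cite{BL06}. We find one quickly by giving up on a few vertices. Below, $A_\sigma[U]$ is the principal submatrix on $U$.

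\begin{theorem}\label{thm:sign}
For every constant $\delta>0$ there are constants $c$ and $N_0$ with the following property. We are given $\eta\in(0,1/2]$ and an unweighted graph with $N\geq N_0$ vertices and maximum degree at most $\Delta$, where $\Delta$ is an integer with $(\lg N/\eta)^c\leq\Delta\leq N$. In $O((N\Delta+N^{1+\delta})(\lg N/\eta)^c)$ time, we can deterministically find a signing $\sigma$ and a vertex set $U$ such that
\[|V\setminus U|\leq\eta N\qquad\text{and}\qquad\|A_\sigma[U]\|\leq\eta\Delta .\]
\end{theorem}

\subsection{Signings and closed walks}
The classic way to bound $\|A_\sigma\|$ is to bound the trace of a power of $A_\sigma$, that is, the sum of the signs of all closed walks of some length. There are far too many such walks for us to list. We will show that an almost-linear number of them, chosen without looking at the signs, is enough.

Write the vertex names with a constant number $\ell$ of digits, and start with the walks of length one. In round $j$, we glue together pairs of walks that end in the same vertex and whose start vertices agree in digit $j$. After $\ell$ rounds, the two ends of every walk agree in all digits, so the walks are closed. We do not glue all eligible pairs, only those adjacent in an explicit expander, so the number of walks grows slowly. By Cauchy--Schwarz, a bias in the signs survives each round, although it gets squared. Hence a signing that is unbiased on the closed walks was unbiased from the start. Making it unbiased on the closed walks only requires us to satisfy half of a list of parity constraints.

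Several known ideas enter here. Gluing along an expander is the derandomized squaring of Rozenman and Vadhan \cite{RV05}. Matching one digit at a time is how Blum, Kalai, and Wasserman \cite{BKW03} learn noisy parities. For dense graphs, Kohayakawa, R\"odl, and Thoma \cite{KRT03} and Fox, Lov\'asz, and Zhao \cite{FLZ19} test regularity using only pairs of vertices adjacent in an expander. Short cycles were used for randomized sparsification by Chu et al.~\cite{CGPSSW18}. What appears to be new is a sparse family of closed walks that controls the spectral norm of a sparse signed graph.

\subsection{The overall algorithm}
We split the vertices so that the maximum degree $\Delta$ is about $m/n$, and apply Theorem~\ref{thm:sign} repeatedly, halving the degrees each time. The result is a sparse graph $H$ whose scaled adjacency matrix approximates that of $G$ with an additive error that is small compared with $\Delta$. See \cite{BST19} for additive notions of sparsification.

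As in \cite{ST11}, an additive error becomes a relative error inside an expander. We compute the expanders in $H$ rather than in $G$. This is why the super-linear cost of deterministic expander decomposition only shows up in the term $n^{1+\delta}$. A remaining difficulty is that some vertices may have different degrees in $G$ and in the scaled $H$, and that removing them changes the degrees of others. We show that this trimming process stops early. This takes care of a constant fraction of the edges of $G$, and we repeat on the rest.

\subsection{Notations}
We write $\lg$ for $\log_2$, and $\|\cdot\|$ for the Euclidean norm of a vector and the spectral norm of a matrix. The indicator vector of a set $T$ is $\one_T$. The adjacency matrix of $G$ is $A_G$, and $G[T]$ is the subgraph induced by $T$. The volume $\vol(T)$ is the sum of the degrees in $T$. A graph has \emph{conductance at least $\phi$} if every vertex set $T$ is left by at least $\phi\min\{\vol(T),\vol(V\setminus T)\}$ edges.

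The constant $\delta\leq1$ is fixed throughout, and hidden constants may depend on it. The notation $\tO$ hides factors $(\log(nW)/\eps)^{O(1)}$. We assume that $n$ is larger than any constant we need and that $\eps\geq1/n$, since otherwise $G$ itself satisfies Theorem~\ref{thm:main}. The model is a RAM with words of $O(\log(nW))$ bits.

\subsection{Contents}
Section~\ref{sec:walks} states our tool for signing by closed walks. Section~\ref{sec:high} uses it to prove Theorem~\ref{thm:sign} for high degrees, which is the simplest case, and Section~\ref{sec:low} handles low degrees. Section~\ref{sec:alg} derives Theorem~\ref{thm:main}. The tool itself is proved in Section~\ref{sec:proofs}, and the applications are in Section~\ref{sec:apps}.

\section{Signing by closed walks}\label{sec:walks}
We use explicit expanders of all sizes. Let $J_s$ be the $s\times s$ matrix with all entries $1/s$.

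\begin{fact}\label{fact:exp}
There is an absolute constant $c_0\geq1$ such that for every $\lambda\in(0,1/2]$ there is an integer $D\leq\lambda^{-c_0}$ with the following property. For every $s\geq1$, in $O(sD)$ time we can construct a directed multigraph on $s$ vertices with all in- and out-degrees equal to $D$, whose adjacency matrix divided by $D$ is a matrix $X_s$ with $\|X_s-J_s\|\leq\lambda$.
\end{fact}
This is standard. Take the Gabber--Galil expander \cite{GG81} on $\lceil\sqrt s\,\rceil^2\leq2s$ vertices, merge pairs of vertices until $s$ remain, add loops to make it regular and lazy, and take a power of order $\log(1/\lambda)$.

\subsection{Spread families}
Let $G$ be an unweighted graph on $N$ vertices. To make it regular, we will add \emph{dummy loops}. They count as edges in walks, but every signing gives them the value $0$. The sign $\sigma(P)\in\{-1,0,1\}$ of a walk $P$ is the product of the values of its edges, taken with multiplicity.

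A \emph{family} is a multiset $\cP$ of walks of a common length $t$. It is \emph{$\Gamma$-regular} if every vertex is the start of exactly $\Gamma$ walks and the end of exactly $\Gamma$ walks. For a given signing, we then define
\[Q_\cP(x)=\frac1\Gamma\sum_{P\in\cP}\sigma(P)\,x_{\first(P)}\,x_{\last(P)} .\]
For positive integers $\ell,q$ and a real $\tau$, we call $\cP$ \emph{$(\ell,q,\tau)$-spread} if the following hold.
\begin{itemize}
\item[(S1)] For any $q$ distinct positions in $\{1,\ldots,t\}$ and any $q$ edges, at most $\tau\Gamma$ walks have these edges at these positions.
\item[(S2)] All but a fraction $\tau$ of the walks have more than $\ell(q-1)$ edges that they traverse exactly once.
\end{itemize}

\begin{theorem}\label{thm:close}
Let $\ell$ and $b$ be positive integers with $b^\ell\geq N$, let $0<\lambda\leq\beta\leq1/2$, and let $D$ be as in Fact~\ref{fact:exp}. We are given a $\Gamma$-regular $(\ell,q,\tau)$-spread family $\cP$ of walks of length $t$. Put $Z=N\Gamma(2D)^\ell t$. In $O(|E|+Z\log Z)$ time, we can deterministically find a signing and a vertex set $U$ such that
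\[|V\setminus U|\leq(\ell+1)(2^\ell t^2)^q\,\frac{\lambda+b\tau}{\beta}\,N,\]
and such that $|Q_\cP(x)|\leq2\beta^{1/2^\ell}$ for every unit vector $x$ supported on $U$.
\end{theorem}
We postpone the proof to Section~\ref{sec:proofs}.

\subsection{The parameters in our applications}
For the proof of Theorem~\ref{thm:sign}, we fix the constants
\[\ell=\lceil24/\delta\rceil,\qquad K=\ell+2,\qquad a=2^{\ell+1}K,\qquad c=100\,c_0\,\ell\,(a+7),\]
and assume $\lg N\geq2^{\ell+3}$. We also set
\[b=\lceil N^{1/\ell}\rceil,\qquad y=\frac{\lg N}{\eta},\qquad\beta=y^{-aq},\qquad\lambda=y^{-(a+5)q},\]
where $q$ will depend on the case. The assumption of Theorem~\ref{thm:sign} now reads $\Delta\geq y^c$.

\begin{corollary}\label{cor:close}
With these parameters, if $t\leq y$ and $b\tau\leq\lambda$, then Theorem~\ref{thm:close} gives $|V\setminus U|\leq\eta N$ and $|Q_\cP(x)|\leq2y^{-2Kq}$.
\end{corollary}
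\begin{proof}
We have $2(\ell+1)\leq y$ and $2^\ell t^2\leq y^3$. The fraction of vertices outside $U$ is therefore at most $y\cdot y^{3q}\cdot\lambda/\beta\leq1/y\leq\eta$. Moreover, $\beta^{1/2^\ell}=y^{-2Kq}$.
\end{proof}

\section{Signing a graph of high degree}\label{sec:high}
\begin{proof}[Proof of Theorem~\ref{thm:sign} when $\Delta\geq b^2$]
Add $\Delta-\deg(v)$ dummy loops at each vertex $v$. Let $\cP$ consist of walks of length $t=1$, namely each real edge in both directions and each dummy loop once. This family is $\Delta$-regular, and $Q_\cP(x)=x\tr A_\sigma x/\Delta$.

Put $q=1$ and $\tau=2/\Delta$. An edge lies in at most two walks, which gives (S1), and (S2) is trivial. Since $b\leq\sqrt\Delta$, we have $b\tau\leq2\Delta^{-1/2}\leq2y^{-c/2}\leq\lambda$. Corollary~\ref{cor:close} gives $|V\setminus U|\leq\eta N$ and
\[|x\tr A_\sigma x|\leq2y^{-2K}\Delta\leq\eta\Delta\]
for all unit vectors $x$ supported on $U$. As $A_\sigma$ is symmetric, $\|A_\sigma[U]\|\leq\eta\Delta$. Finally, $Z\leq N\Delta\,2^\ell y^{c_0(a+5)\ell}$, so the time is $O(N\Delta y^c)$.
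\end{proof}

This case alone is enough to sparsify down to about $n^{1+\delta}$ edges. To get to $\tO(n)$ edges, we must also sign graphs of lower degree.

\section{Signing a graph of low degree}\label{sec:low}
We now assume $\Delta<b^2$. The single edges are no longer spread well enough, so we start from longer walks. We need a small family that behaves like the family of all walks of length $t$, and in which a small part of a walk says a lot about the rest. An expander will give the first property and a Reed--Solomon code the second.

\subsection{Colors and words}
Choose a prime $p$ with $2\Delta\leq p\leq4\Delta$. Greedily color the edges with elements of $\F_p$ so that adjacent edges get different colors. This takes $O(N\Delta^2)=O(Nb^4)$ time. If a color is missing at a vertex, add a dummy loop of that color. Every vertex now has exactly one edge of each color.

Let $M_\alpha$ be the signed adjacency matrix of the edges of color $\alpha$. It is symmetric with at most one non-zero entry per row, so $\|M_\alpha\|\leq1$. The average of the $M_\alpha$ is
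\[M=A_\sigma/p .\]
A word $w\in\F_p^t$ and a start vertex determine a walk, which follows the colors $w_1,\ldots,w_t$. For a fixed word, the map from start to end is a permutation of $V$, and the $N$ resulting walks satisfy
\begin{equation}\label{eq:word}
\sum_P\sigma(P)\,x_{\first(P)}\,x_{\last(P)}=x\tr M_{w_1}\cdots M_{w_t}x .
\end{equation}

Let $q$ be the smallest positive even integer with $p^q\geq b^4$, and put $t=Kq$. Then
\begin{equation}\label{eq:pq}
p^q\leq b^4p^2\leq16b^8 .
\end{equation}
Since $\lg p\geq100$, we also have $q\leq2+(\lg b)/25$. This gives $t\leq3\ell q\leq7\ell+0.12\lg N\leq y\leq p$.

Place the expander of Fact~\ref{fact:exp} on the set $\F_p^q$. Choose a walk $(g^1,\ldots,g^K)$ in this expander, and concatenate its $K$ vertices into a string $g\in\F_p^t$. Choose also a polynomial $f$ over $\F_p$ of degree less than $q$. These choices define the word
\[w_i=g_i+f(i),\qquad i=1,\ldots,t.\]
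The family $\cP$ has one walk for each expander walk, polynomial, and start vertex. It is $\Gamma$-regular with $\Gamma=p^{2q}D^{K-1}$.

\subsection{The family is spread}
\begin{lemma}\label{lem:spread}
The family $\cP$ is $(\ell,q,\tau)$-spread with $\tau=2t^qp^{-q/2}$.
\end{lemma}
\begin{proof}
For (S1), fix $q$ positions and $q$ edges. The colors of these edges prescribe $q$ letters of the word. For each of the $p^qD^{K-1}$ expander walks, this prescribes $f$ at $q$ distinct points, hence $f$ itself, and hence the whole word. Colors can be followed backwards as well as forwards. A walk with a known word is therefore determined by its edge at one position and the direction in which that edge is traversed. So there are at most $2p^qD^{K-1}=2p^{-q}\Gamma\leq\tau\Gamma$ walks.

For (S2), fix $g$ and choose $f$ uniformly. Any $q$ letters of $w$ are then independent and uniform. Call a position \emph{repeated} if its letter occurs elsewhere in $w$. A letter occurring $r\geq2$ times gives at least $r/3$ disjoint pairs of equal letters. Thus, if more than $2q$ positions are repeated, there are $q/2$ disjoint pairs of positions with equal letters. By a union bound, this has probability at most $t^qp^{-q/2}\leq\tau$. Otherwise, at least $t-2q=\ell q$ colors occur exactly once in $w$, and the corresponding edges are traversed exactly once.
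\end{proof}

\subsection{The family imitates a power}
The next lemma is the usual analysis of an expander walk with matrix values, as in \cite{JMRW22}.

\begin{lemma}\label{lem:power}
For every signing and every unit vector $x$, we have $|Q_\cP(x)-x\tr M^tx|\leq K\lambda$.
\end{lemma}
\begin{proof}
Fix $f$. For $j=1,\ldots,K$ and $z\in\F_p^q$, let $R_j(z)$ be the product of the $q$ matrices $M_{w_i}$ in block $j$ of the word when $g^j=z$. Then $\|R_j(z)\|\leq1$, and the average of $R_j(z)$ over all $z$ is $M^q$.

Let $R_j$ be the block-diagonal matrix with blocks $R_j(z)$, and let $\hat x$ be the unit vector consisting of $p^q$ copies of $p^{-q/2}x$. Write $X=X_{p^q}\otimes I$. The average of \eqref{eq:word} over all expander walks is
\[\hat x\tr R_1XR_2X\cdots XR_K\,\hat x .\]
All factors have norm at most $1$. Replacing the $K-1$ copies of $X$ by $J_{p^q}\otimes I$, one at a time, therefore changes the value by at most $(K-1)\lambda$. After the replacement the blocks are independent, and the value is $x\tr M^tx$. Now average over $f$.
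\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign} when $\Delta<b^2$]
Since $b\leq p^{q/4}$, $t\leq y$, and $p\geq y^c$, we have
\[b\tau\leq2t^qp^{-q/4}\leq y^{2q-cq/4}\leq\lambda .\]
By Lemma~\ref{lem:spread}, we can apply Corollary~\ref{cor:close}, and we get $|V\setminus U|\leq\eta N$. Let $x$ be a unit vector supported on $U$. As $t$ is even and $M$ is symmetric, Jensen's inequality in an eigenbasis of $M$ gives $(x\tr Mx)^t\leq x\tr M^tx$. By Lemma~\ref{lem:power} and $\lambda\leq y^{-2t}$,
\[(x\tr Mx)^t\leq2y^{-2t}+K\lambda\leq(K+2)y^{-2t}\leq y^{-t}.\]
Hence $|x\tr A_\sigma x|\leq p/y\leq4\Delta/y\leq\eta\Delta$, as required.

For the running time, note that $D^{K-1+\ell}\leq y^{c_0(a+5)(2\ell+1)q}\leq y^{cq}\leq p^q$. With \eqref{eq:pq}, this gives
\[Z\leq2^\ell t\,Np^{3q}=O(tNb^{24})=O(N^{1+\delta}\log N).\]
This also bounds the time to write down $\cP$. The proof of Theorem~\ref{thm:sign} is complete.
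\end{proof}

\section{The sparsification algorithm}\label{sec:alg}
Most of this section is about the following step.

\begin{lemma}\label{lem:step}
Given an unweighted graph with $n$ vertices and $m\geq n$ edges, in $\tO(m+n^{1+\delta})$ time we can deterministically find a set $F$ of at least $m/4$ edges, and an $\eps$-sparsifier of $(V,F)$ with $\tO(n)$ edges.
\end{lemma}

Put $\Delta=\lceil m/n\rceil$. Split each vertex $v$ into $\lceil\deg(v)/\Delta\rceil$ copies, sharing its edges among them so that each copy gets at most $\Delta$. This gives at most $3n$ vertices, and we add isolated vertices to get exactly $N=3n$. The new graph has no parallel edges, and
\begin{equation}\label{eq:size}
\Delta\leq N,\qquad N\Delta\leq6m .
\end{equation}
A sparsifier for a set of edges in the split graph is also one in the original graph, as we see by giving all copies of $v$ the value $x_v$. Until the end of the proof of Lemma~\ref{lem:step}, $G$ denotes the split graph, and $h=\lceil\lg N\rceil$.

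\subsection{Halving the degrees}
\begin{lemma}\label{lem:halve}
For $\eta\in(0,1/2]$, in $(N\Delta+N^{1+\delta})(\lg N/\eta)^{O(1)}$ time, we can find a vertex set $U$, a spanning subgraph $H$ of $G[U]$, and a positive integer $\omega$ such that, with $d=\Delta/\omega$,
\begin{itemize}
\item[(i)] $|V\setminus U|\leq\eta N$,
\item[(ii)] $H$ has maximum degree at most $2d$, and $d\leq(\lg N/\eta)^{O(1)}$,
\item[(iii)] $\|A_G[U]-\omega A_H\|\leq\eta\Delta$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\eta'=\eta/(4h^2)$, and let $k\geq0$ be the smallest integer with $\Delta/2^k<2(\lg N/\eta')^c$. Then $k\leq h$. Put $\Delta_j=(1+1/(2h))^j\Delta/2^j$, so that $\Delta\leq2^j\Delta_j\leq2\Delta$ for $j\leq k$. Starting from $G_0=G$, we construct graphs $G_j$ on $V$ of maximum degree at most $\Delta_j$.

For $j<k$, apply Theorem~\ref{thm:sign} to $G_j$ with $\eta'$ and $\lfloor\Delta_j\rfloor$. This gives a signing $\sigma_j$ and a set $U'_j$. The vector $A_{\sigma_j}[U'_j]\one$ lists the signed degrees in $G_j[U'_j]$, and its squared norm is at most $\eta'^2\Delta_j^2N$. Hence at most $4h^2\eta'^2N$ of the signed degrees exceed $\Delta_j/(2h)$. Remove these vertices from $U'_j$ to get $U_j$, and let $G_{j+1}$ consist of the positive edges of $G_j[U_j]$. A vertex of $U_j$ has at most $(\Delta_j+\Delta_j/(2h))/2=\Delta_{j+1}$ positive edges, as required.

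Let $U=V\cap\bigcap_{j<k}U_j$, $H=G_k[U]$, and $\omega=2^k$. Then (ii) is immediate, and (i) holds since $h(\eta'+4h^2\eta'^2)\leq\eta$. On $U$, we have $2A_{G_{j+1}}-A_{G_j}=A_{\sigma_j}$. Summing with weights $2^j$ gives
\[\|A_G[U]-\omega A_H\|\leq\sum_{j<k}2^j\eta'\Delta_j\leq2h\eta'\Delta\leq\eta\Delta.\qedhere\]
\end{proof}

\subsection{Clusters}
We need two known results on expanders. The first is the expander decomposition of Chuzhoy et al., with their trade-off parameter set to a constant of order $1/\delta$.

\begin{fact}[\cite{CGLNPS20}]\label{fact:decomp}
For every constant $\delta>0$ there is a constant $c_1$ such that the following holds with $\phi=(\lg N)^{-c_1}$. Given an unweighted graph with at most $N$ vertices and $m'$ edges, in $O(N+m'^{\,1+\delta})$ time we can deterministically partition the vertices into \emph{clusters} so that each cluster induces a graph of conductance at least $\phi$, and at most $m'/4$ edges join different clusters.
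\end{fact}

The second is the expander pruning of Saranurak and Wang.

\begin{fact}[\cite{SW19}]\label{fact:prune}
Consider a graph with $m'$ edges and conductance at least $\phi$, subject to an online sequence of at most $\phi m'/10$ edge deletions. We can deterministically maintain a growing set of \emph{pruned} vertices such that, after $i$ deletions, the pruned vertices have volume at most $8i/\phi$, and the current graph without them has conductance at least $\phi/6$. The total time for $i$ deletions is $O(m'+i\phi^{-2}\log m')$.
\end{fact}

With $\phi$ from Fact~\ref{fact:decomp}, we set
\[\kappa=\frac{\phi}{10^4},\qquad\theta=\frac{\eps\kappa\phi^2}{288},\qquad\eta=\frac{\kappa\theta}{h+1}.\]
All three have inverses that are $\tO(1)$. Apply Lemma~\ref{lem:halve} with this $\eta$, and put
\[B=(A_G[U]-\omega A_H)/\Delta,\qquad\text{so that}\qquad\|B\|\leq\eta .\]
At most $\eta N\Delta$ edges of $G$ have an end outside $U$. Evaluating $B$ on the all-ones vector and using \eqref{eq:size}, we get
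\begin{equation}\label{eq:H}
\omega|E(H)|\geq|E(G[U])|-\eta N\Delta/2\geq m-9\eta m\geq0.9\,m .
\end{equation}

Now apply Fact~\ref{fact:decomp} to $H$. For a cluster $S$, let $m_S=|E(H[S])|$, and call $S$ \emph{thick} if $m_S\geq d|S|/50$. By \eqref{eq:size} and \eqref{eq:H}, the other clusters together contain at most $Nd/50\leq0.12\,m/\omega\leq|E(H)|/4$ edges of $H$. Therefore
\begin{equation}\label{eq:thick}
\sum_{S\text{ thick}}m_S\geq|E(H)|/2 .
\end{equation}

\subsection{Trimming}
We trim each thick cluster $S$ to a subset $T$, starting from $T=S$. Note that
\[(B\one_T)_v=\big(\deg_{G[T]}(v)-\omega\deg_{H[T]}(v)\big)/\Delta\qquad\text{for }v\in T.\]
A vertex $v\in T$ is \emph{unbalanced} if $|(B\one_T)_v|>\theta$, and \emph{weak} if $\deg_{H[T]}(v)<\kappa d$. We run the algorithm of Fact~\ref{fact:prune} on $H[S]$, and repeat the following as long as $T$ has an unbalanced or weak vertex $v$:
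\begin{quote}
Report the edges of $H[T]$ at $v$ as deletions to the pruning algorithm. Remove $v$ and all pruned vertices from $T$.
\end{quote}
After each iteration, the unpruned part of the current graph is $H[T]$ together with some isolated vertices. So $H[T]$ has conductance at least $\phi/6$, provided that we do not exceed the number of deletions allowed.

A removal may unbalance other vertices. The next lemma bounds the total effect, whatever the order of the removals. Its proof is the dyadic argument of Rademacher and Menshov.

\begin{lemma}\label{lem:unbalanced}
Along any decreasing sequence of subsets $T$ of $S$, at most $\kappa^2|S|$ vertices are ever unbalanced.
\end{lemma}
\begin{proof}
Order $S$ so that each $T$ in the sequence is a prefix. For $j=0,\ldots,h$, cut the order into consecutive blocks of length $2^j$, the last of which may be shorter. Each prefix is a disjoint union of at most $h+1$ blocks. By Cauchy--Schwarz, for every vertex $v$ and every $T$ in the sequence,
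\[(B\one_T)_v^2\leq(h+1)\sum_{I}(B\one_I)_v^2,\]
where $I$ runs over the blocks of all $h+1$ levels. The right side does not depend on $T$. Its sum over all $v$ is at most $(h+1)\sum_I\eta^2|I|=(h+1)^2\eta^2|S|=\kappa^2\theta^2|S|$. So it exceeds $\theta^2$ for at most $\kappa^2|S|$ vertices.
\end{proof}

\begin{lemma}\label{lem:survive}
The trimming reports at most $\phi m_S/100$ deletions, and it ends with $|E(H[T])|\geq0.9\,m_S$.
\end{lemma}
\begin{proof}
A weak vertex causes fewer than $\kappa d$ deletions, and an unbalanced one at most $2d$. By Lemma~\ref{lem:unbalanced}, at any point of the process the total is at most
\[\kappa d|S|+2\kappa^2d|S|\leq2\kappa d|S|\leq100\,\kappa\,m_S=\phi m_S/100 .\]
This count does not use Fact~\ref{fact:prune}, so it shows that we stay within the number of deletions allowed there. An edge lost from $H[S]$ was either deleted or has a pruned end. There are at most $m_S/100+8m_S/100$ such edges.
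\end{proof}

\begin{lemma}\label{lem:relative}
When the trimming ends, $H[T]$ with weight $\omega$ on each edge is an $\eps$-sparsifier of $G[T]$, and $|E(G[T])|\geq\frac34\omega|E(H[T])|$.
\end{lemma}
\begin{proof}
Let $Y=L_{G[T]}-\omega L_{H[T]}$. Then $Y/\Delta$ is the diagonal matrix with entries $(B\one_T)_v$ minus $B[T]$. No vertex is unbalanced, so $\|Y\|\leq(\theta+\eta)\Delta\leq2\theta\Delta$. Also, $Y\one=0$.

Consider any $x\in\mathbb R^T$. Adding a constant to all coordinates changes neither $x\tr Yx$ nor $x\tr L_{H[T]}x$, so we may assume $\sum_v\deg_{H[T]}(v)x_v=0$. The graph $H[T]$ has conductance at least $\phi/6$ and no weak vertex. By Cheeger's inequality,
\[\omega\,x\tr L_{H[T]}x\geq\omega\,\frac{\phi^2}{72}\sum_v\deg_{H[T]}(v)x_v^2\geq\frac{\kappa\phi^2}{72}\,\Delta\|x\|^2 .\]
By the choice of $\theta$,
\[|x\tr Yx|\leq2\theta\Delta\|x\|^2\leq\frac\eps2\,\omega\,x\tr L_{H[T]}x .\]
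This gives the first claim, since $1/(1+\eps/2)\geq1-\eps$ and $1/(1-\eps/2)\leq1+\eps$. Summing over the coordinate vectors $x$ gives the second.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $F$ be the union of the edge sets of the graphs $G[T]$, one for each thick cluster. By Lemma~\ref{lem:relative}, the union of the graphs $H[T]$, with weight $\omega$, is an $\eps$-sparsifier of $(V,F)$. It has at most $Nd=\tO(n)$ edges. Lemmas~\ref{lem:survive} and~\ref{lem:relative}, with \eqref{eq:H} and \eqref{eq:thick}, give
\[|F|\geq\tfrac34\cdot0.9\cdot\tfrac12\cdot0.9\,m\geq m/4 .\]
Lemma~\ref{lem:halve} takes $\tO(m+n^{1+\delta})$ time. Since $H$ has $\tO(n)$ edges, the decomposition takes $\tO(n^{1+\delta})$ time and the pruning takes $\tO(n)$ time. To find unbalanced and weak vertices, we maintain the degrees in $G[T]$ and $H[T]$ as vertices leave $T$. This takes $O(m)$ time in total.
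\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round each weight down to its $\lceil\lg(4/\eps)\rceil+1$ leading binary digits. This decreases it by at most a fraction $\eps/4$, and leaves $O(\eps^{-1}\log(2W))$ distinct weights. Treat the edges of each weight as an unweighted graph. Apply Lemma~\ref{lem:step} to it with accuracy $\eps/4$, remove $F$, and repeat. After $O(\log n)$ iterations, fewer than $n$ edges remain, and we keep these as they are.

The sets $F$ and the kept edges partition the edge set, and Laplacians are additive. The union of all the sparsifiers and kept edges, each scaled by its rounded weight, is therefore an $\eps/4$-sparsifier of the rounded graph, and an $\eps$-sparsifier of $G$. We have used Lemma~\ref{lem:step} $\tO(1)$ times, so the bounds on size and time follow.
\end{proof}

\subsection{Log-factors}
We have made no attempt to optimize $C$. The constant $c$ is $2^{O(1/\delta)}$, and $c_1$ is $O(1/\delta^2)$, so $C=2^{O(1/\delta)}$. The exponential comes from the $\ell$ rounds of gluing, each of which squares the bias that we have to detect.

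\section{Closed walks: the proofs}\label{sec:proofs}
It remains to prove Theorem~\ref{thm:close}. We are given a $\Gamma$-regular $(\ell,q,\tau)$-spread family $\cP$ of walks of length $t$, and $b^\ell\geq N$.

\subsection{Closing the walks}
Name the vertices by distinct strings of $\ell$ digits in base $b$. We construct families $\cP_0=\cP,\cP_1,\ldots,\cP_\ell$ as follows. For $j<\ell$, divide $\cP_j$ into \emph{lists}. Two walks go in the same list if they have the same end and their starts agree in digit $j+1$. There are at most $Nb$ non-empty lists. On each of them, place the expander of Fact~\ref{fact:exp}. For each arc $(P,P')$ of each expander, $\cP_{j+1}$ gets one member, namely $P$ followed by the reverse of $P'$. This walk goes from $\first(P)$ to $\first(P')$, and its sign is $\sigma(P)\sigma(P')$.

Put $\Gamma_j=\Gamma D^j$ and $Q_j=Q_{\cP_j}$.

\begin{lemma}\label{lem:closed}
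The family $\cP_j$ is $\Gamma_j$-regular, and the start and end of each of its walks agree in the first $j$ digits. In particular, all walks in $\cP_\ell$ are closed.
\end{lemma}
\begin{proof}
We use induction on $j$. Each member of $\cP_j$ is the tail of $D$ arcs and the head of $D$ arcs, which gives the regularity of $\cP_{j+1}$. If $P$ and $P'$ are in the same list, then their starts agree with the common end in the first $j$ digits, and with each other in digit $j+1$.
\end{proof}

\begin{lemma}\label{lem:square}
For every signing, every unit vector $x$, and every $j<\ell$,
\[Q_j(x)^2\leq Q_{j+1}(x)+\lambda .\]
\end{lemma}
\begin{proof}
For $P\in\cP_j$, put $r_P=\sigma(P)x_{\first(P)}$. For a list $\Lambda$, let $v(\Lambda)$ be the common end of its walks, and let $r_\Lambda$ be the vector $(r_P)_{P\in\Lambda}$. By Cauchy--Schwarz,
\[Q_j(x)^2=\Big(\frac1{\Gamma_j}\sum_\Lambda x_{v(\Lambda)}\sum_{P\in\Lambda}r_P\Big)^2
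\leq\Big(\frac1{\Gamma_j}\sum_\Lambda|\Lambda|\,x_{v(\Lambda)}^2\Big)\Big(\frac1{\Gamma_j}\sum_\Lambda r_\Lambda\tr J_{|\Lambda|}\,r_\Lambda\Big).\]
The first factor is $1$, since each vertex is the end of $\Gamma_j$ walks. In the second, we use
\[r_\Lambda\tr J_{|\Lambda|}r_\Lambda\leq r_\Lambda\tr X_{|\Lambda|}r_\Lambda+\lambda\|r_\Lambda\|^2 .\]
By the construction of $\cP_{j+1}$,
\[\frac1{\Gamma_j}\sum_\Lambda r_\Lambda\tr X_{|\Lambda|}r_\Lambda=\frac1{\Gamma_jD}\sum_{\text{arcs }(P,P')}r_Pr_{P'}=Q_{j+1}(x).\]
Finally, $\sum_\Lambda\|r_\Lambda\|^2\leq\Gamma_j$, since each vertex is the start of $\Gamma_j$ walks.
\end{proof}

\subsection{Few walks are degenerate}
A walk is \emph{degenerate} if it traverses every edge an even number of times. No signing can make such a walk negative, so we need them to be rare.

\begin{lemma}\label{lem:degenerate}
The fraction of degenerate walks in $\cP_\ell$ is at most $\tau+\ell(2^\ell t^2)^q(\lambda+b\tau)$.
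\end{lemma}
\begin{proof}
Choose a uniformly random member $P_\ell$ of $\cP_\ell$. For $j=\ell-1,\ldots,0$, let $(P_j,P'_j)$ be the arc that produced $P_{j+1}$. Each member of $\cP_j$ is the tail of exactly $D$ arcs. By downward induction, $P_j$ is thus uniform in $\cP_j$, and $(P_j,P'_j)$ is uniform among the arcs on $\cP_j$. The walk $P_\ell$ consists of $P_0$ followed by the reverses of $P'_0,\ldots,P'_{\ell-1}$.

By (S2), except with probability $\tau$, there are more than $\ell(q-1)$ edges that $P_0$ traverses exactly once. If $P_\ell$ is degenerate, each of these edges also occurs in some $P'_j$, so one of the walks $P'_j$ contains $q$ of them. Hence there are an index $j$, a tuple of $q$ distinct positions among the first $t$ of $P_j$, and a tuple of $q$ positions of $P'_j$, at which the two walks have the same $q$-tuple of edges. There are at most $\ell\,t^q(2^\ell t)^q$ choices of index and positions. We fix one, and show that the tuples of edges coincide with probability at most $\lambda+b\tau$.

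Consider a list $\Lambda$ of $\cP_j$ with $s$ walks. For a $q$-tuple $e$ of edges, let $A_e$ be the set of walks in $\Lambda$ that have $e$ at the first tuple of positions, and let $A'_e$ be the set that have $e$ at the second. Each of the two collections partitions $\Lambda$. Every member of $\cP_0$ is the initial part of exactly $D^j$ members of $\cP_j$, so (S1) gives $|A_e|\leq\tau\Gamma_j$. The number of arcs that go from $A_e$ to $A'_e$ for some $e$ is
\[D\sum_e\one_{A_e}\tr X_s\one_{A'_e}\leq D\sum_e\Big(\frac{|A_e||A'_e|}s+\lambda\sqrt{|A_e||A'_e|}\Big)\leq D(\tau\Gamma_j+\lambda s).\]
There are at most $Nb$ lists, and their sizes add up to $N\Gamma_j$. In total we get at most $(b\tau+\lambda)N\Gamma_jD$ arcs, out of $N\Gamma_jD$.
\end{proof}

\subsection{Choosing the signs}
\begin{proof}[Proof of Theorem~\ref{thm:close}]
Construct $\cP_\ell$ and fix an order of the real edges. A walk that uses a dummy loop has sign $0$, so we ignore it. Assign each remaining non-degenerate walk of $\cP_\ell$ to the last edge, in the fixed order, that it traverses an odd number of times.

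Now choose the signs in order. When we reach an edge $e$, the sign of each walk assigned to $e$ is $\sigma(e)$ times a value that is already known. We choose $\sigma(e)$ so that the signs of these walks sum to at most $0$. In the end, $\sum_{P\in\cP_\ell}\sigma(P)$ is at most the number of degenerate walks.

By Lemma~\ref{lem:closed}, the form $Q_\ell$ is diagonal:
\[Q_\ell(x)=\sum_vz_vx_v^2,\qquad\text{where}\quad z_v=\frac1{\Gamma_\ell}\sum_{P\in\cP_\ell,\ \first(P)=v}\sigma(P).\]
Applying Lemma~\ref{lem:square} to a coordinate vector shows that $z_v+\lambda\geq0$ for every $v$. By Lemma~\ref{lem:degenerate},
\[\sum_v(z_v+\lambda)\leq\big(\lambda+\tau+\ell(2^\ell t^2)^q(\lambda+b\tau)\big)N\leq(\ell+1)(2^\ell t^2)^q(\lambda+b\tau)N .\]
Let $U=\{v\mid z_v\leq\beta\}$. The bound on $|V\setminus U|$ follows from Markov's inequality.

Let $x$ be a unit vector supported on $U$. Then $|Q_\ell(x)|\leq\beta$, since $-\lambda\leq z_v\leq\beta$ on $U$. We claim that $|Q_j(x)|\leq2\beta^{2^{j-\ell}}$ for all $j\leq\ell$. Indeed, if this holds for $j+1$, then Lemma~\ref{lem:square} and $\lambda\leq\beta$ give
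\[Q_j(x)^2\leq2\beta^{2^{j+1-\ell}}+\beta\leq4\beta^{2^{j+1-\ell}} .\]
The case $j=0$ is the bound we want.

The total length of the walks in $\cP_\ell$ is $Z$, and the total length in all the families is at most $2Z$. We form the lists and find the edges of odd multiplicity by sorting. Everything else takes time linear in $|E|+Z$.
\end{proof}

\section{Cuts and linear systems}\label{sec:apps}
Any deterministic algorithm for a cut problem can now be run on $\tO(n)$ edges at the cost of a factor $1+\eps$. In particular, an $m^{1+o(1)}$ time algorithm becomes a near-linear time approximation algorithm when $m\geq n^{1+\delta}$. For linear systems, we do not even lose accuracy. Write $\|x\|_G=\sqrt{x\tr L_Gx}$, and let $L_G^+$ be the pseudoinverse of $L_G$.

\begin{corollary}\label{cor:apps}
Let $G$ be connected with polynomially bounded integer weights. The following can be done deterministically.
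\begin{itemize}
\item[(i)] In $\tO(m+n^{1+\delta})$ time, find a weighted tree on $V$ such that, for all vertices $s\neq t$, removing a lightest edge on the tree path from $s$ to $t$ defines a $(1+\eps)$-approximate minimum $s$-$t$ cut of $G$.
\item[(ii)] Given $r\perp\one$ and $\gamma\in(0,1/2]$, find $x$ with $\|x-L_G^+r\|_G\leq\gamma\|L_G^+r\|_G$, using $(m+n^{1+\delta})\log^{O(1)}n\cdot\log(1/\gamma)$ arithmetic operations.
\end{itemize}
\end{corollary}
\begin{proof}
Our sparsifiers have polynomially bounded integer weights. For (i), compute an $\eps/3$-sparsifier. Then compute its Gomory--Hu tree with the deterministic almost-linear time algorithm of Abboud et al.~\cite{AKL+25}.

For (ii), compute a $1/10$-sparsifier $H$. The deterministic solver of \cite{CGLNPS20} solves a system in $L_H$ with relative error $1/10$ in the norm $\|\cdot\|_H$, using $n^{1+o(1)}$ operations. Start with $x=0$, and repeatedly add to $x$ such an approximation of $L_H^+(r-L_Gx)$. On the vectors orthogonal to $\one$, the operator $L_H^+L_G$ is self-adjoint for $\|\cdot\|_H$, with eigenvalues in $[10/11,10/9]$. Each iteration thus multiplies $\|x-L_G^+r\|_H$ by at most $1/9+(1/10)(10/9)<1/2$. The two norms agree within a constant factor, so $O(\log(1/\gamma))$ iterations suffice.
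\end{proof}

\begin{thebibliography}{99}

\bibitem{AKL+25}
A.~Abboud, R.~Kyng, J.~Li, D.~Panigrahi, M.~Probst~Gutenberg, T.~Saranurak, W.~Yuan, and W.~Yuan.
Deterministic almost-linear-time Gomory--Hu trees.
In \emph{Proc. 66th FOCS}, 2025.

\bibitem{BST19}
N.~Bansal, O.~Svensson, and L.~Trevisan.
New notions and constructions of sparsification for graphs and hypergraphs.
In \emph{Proc. 60th FOCS}, 2019.

\bibitem{BSS12}
J.~Batson, D.~A. Spielman, and N.~Srivastava.
Twice-Ramanujan sparsifiers.
\emph{SIAM J. Comput.}, 41(6):1704--1721, 2012.

\bibitem{BK96}
A.~A. Bencz\'ur and D.~R. Karger.
Approximating $s$-$t$ minimum cuts in $\tO(n^2)$ time.
In \emph{Proc. 28th STOC}, pages 47--55, 1996.

\bibitem{BL06}
Y.~Bilu and N.~Linial.
Lifts, discrepancy and nearly optimal spectral gap.
\emph{Combinatorica}, 26(5):495--519, 2006.

\bibitem{BKW03}
A.~Blum, A.~Kalai, and H.~Wasserman.
Noise-tolerant learning, the parity problem, and the statistical query model.
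\emph{J. ACM}, 50(4):506--519, 2003.

\bibitem{CGPSSW18}
T.~Chu, Y.~Gao, R.~Peng, S.~Sachdeva, S.~Sawlani, and J.~Wang.
Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions.
In \emph{Proc. 59th FOCS}, 2018.

\bibitem{CGLNPS20}
J.~Chuzhoy, Y.~Gao, J.~Li, D.~Nanongkai, R.~Peng, and T.~Saranurak.
A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond.
In \emph{Proc. 61st FOCS}, 2020. Full version: arXiv:1910.08025.

\bibitem{DMVZ20}
D.~Doron, J.~Murtagh, S.~Vadhan, and D.~Zuckerman.
Spectral sparsification via bounded-independence sampling.
In \emph{Proc. 47th ICALP}, 2020.

\bibitem{FLZ19}
J.~Fox, L.~M. Lov\'asz, and Y.~Zhao.
A fast new algorithm for weak graph regularity.
\emph{Combin. Probab. Comput.}, 28(5):777--790, 2019.

\bibitem{GG81}
O.~Gabber and Z.~Galil.
Explicit constructions of linear-sized superconcentrators.
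\emph{J. Comput. Syst. Sci.}, 22(3):407--420, 1981.

\bibitem{HLRW24}
M.~Henzinger, J.~Li, S.~Rao, and D.~Wang.
Deterministic near-linear time minimum cut in weighted graphs.
In \emph{Proc. 35th SODA}, pages 3089--3139, 2024.

\bibitem{HRW17}
M.~Henzinger, S.~Rao, and D.~Wang.
Local flow partitioning for faster edge connectivity.
In \emph{Proc. 28th SODA}, pages 1919--1938, 2017.

\bibitem{JMRW22}
F.~G. Jeronimo, T.~Mittal, S.~Roy, and A.~Wigderson.
Almost Ramanujan expanders from arbitrary expanders via operator amplification.
In \emph{Proc. 63rd FOCS}, 2022.

\bibitem{Kar99}
D.~R. Karger.
Random sampling in cut, flow, and network design problems.
\emph{Math. Oper. Res.}, 24(2):383--413, 1999.

\bibitem{Kar00}
D.~R. Karger.
Minimum cuts in near-linear time.
\emph{J. ACM}, 47(1):46--76, 2000.

\bibitem{KT19}
K.~Kawarabayashi and M.~Thorup.
Deterministic edge connectivity in near-linear time.
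\emph{J. ACM}, 66(1), 2019. Announced at STOC'15.

\bibitem{KRT03}
Y.~Kohayakawa, V.~R\"odl, and L.~Thoma.
An optimal algorithm for checking regularity.
\emph{SIAM J. Comput.}, 32(5):1210--1235, 2003.

\bibitem{LS17}
Y.~T. Lee and H.~Sun.
An SDP-based algorithm for linear-sized spectral sparsification.
In \emph{Proc. 49th STOC}, 2017.

\bibitem{Li21}
J.~Li.
Deterministic mincut in almost-linear time.
In \emph{Proc. 53rd STOC}, 2021.

\bibitem{LV26}
J.~Li and T.~Vaughn.
Deterministic spectral sparsification in almost-linear time for dense graphs.
Preprint, 2026. Cited from memory.

\bibitem{NI92}
H.~Nagamochi and T.~Ibaraki.
A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph.
\emph{Algorithmica}, 7:583--596, 1992.

\bibitem{RV05}
E.~Rozenman and S.~Vadhan.
Derandomized squaring of graphs.
In \emph{Proc. 9th RANDOM}, pages 436--447, 2005.

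\bibitem{SW19}
T.~Saranurak and D.~Wang.
Expander decomposition and pruning: Faster, stronger, and simpler.
In \emph{Proc. 30th SODA}, pages 2616--2635, 2019.

\bibitem{SS11}
D.~A. Spielman and N.~Srivastava.
Graph sparsification by effective resistances.
\emph{SIAM J. Comput.}, 40(6):1913--1926, 2011.

\bibitem{ST11}
D.~A. Spielman and S.-H. Teng.
Spectral sparsification of graphs.
\emph{SIAM J. Comput.}, 40(4):981--1025, 2011. Announced at STOC'04.

\bibitem{Zou12}
A.~Zouzias.
A matrix hyperbolic cosine algorithm and applications.
In \emph{Proc. 39th ICALP}, 2012.

\end{thebibliography}
\end{document}
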